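\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Av}{\operatorname{Av}}
\begin{document}

\title{Eddy viscosity near Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the unforced 3D Navier--Stokes equations near the Couette flow $(y,0,0)$ in a shear-periodic box. Couette flow is linearly stable for every viscosity $\nu$. We show that in any box and for all small $\nu$, there exist time-periodic solutions whose momentum flux and energy dissipation exceed the laminar values by a fixed factor independent of $\nu$. These solutions are within $O(\sqrt\nu)$ of Couette flow in $L^\infty$, and within any prescribed distance in the Lipschitz norm. Their number is at least of order $\nu^{-3/2}$. Each is an array of thin self-sustained layers, which fills the box. In each layer a long Kelvin cat's-eye wave drives a streak, and the mixing done by the streak keeps the wave neutral. The proof uses no numerical computation.
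\end{abstract}

\section{Introduction}

Consider a viscous incompressible fluid with velocity $\vec U=(y,0,0)+\vec u$. The perturbation $\vec u=(u,v,w)$ of the Couette flow satisfies
\begin{equation}\label{NS}
\partial_t\vec u+y\partial_x\vec u+v\vec e_1+\vec u\cdot\nabla\vec u+\nabla p=\nu\Delta\vec u,\qquad \nabla\cdot\vec u=0 .
\end{equation}
We impose the shear-periodic conditions of \cite{LE}, which are the standard setting for homogeneous shear turbulence (\cite{Pumir}): $\vec u$ and $p$ have periods $L_1$ in $x$ and $L_3$ in $z$, and
\begin{equation}\label{BC}
(\vec u,p)(t,x,y+L_2,z)=(\vec u,p)(t,x-L_2t,y,z).
\end{equation}
Let $\Av$ denote the average over the box and over time. For a time-periodic solution, the mean momentum flux equals the mean dissipation. Since the mean shear is $1$, their common value is the effective viscosity
\begin{equation}\label{nueff}
\nu_{\rm eff}=\nu-\Av(uv)=\nu\Av|\nabla\vec U|^2=\nu\left(1+\Av|\nabla\vec u|^2\right).
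\end{equation}
The difference $\nu_{\rm eff}-\nu$ is the eddy viscosity.

Couette flow is linearly stable for all $\nu>0$, both in this setting (\cite{Kelvin}) and between walls (\cite{Romanov}). Yet for small $\nu$ one observes sustained motions which carry more momentum than the laminar flow. This is the Sommerfeld paradox. Most rigorous work concerns its stable side: perturbations of size $\nu^{3/2}$ or $\nu$ decay, depending on the setting (\cite{BGM}, \cite{CWZ}), and the dissipation between walls is bounded above (\cite{DC}). On the other side, Li and Lin \cite{LiLin} and Lin and Zeng \cite{LZ} found unstable shears and steady cat's eyes of the Euler equation arbitrarily near Couette flow. Those structures depend on a defect in the vorticity, which viscosity erases. It was pointed out in \cite{LiLin} that sustained viscous states are hard to construct because there is no bifurcation point to start from.

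To be precise, the problem we consider is the following. Does (\ref{NS})--(\ref{BC}) have sustained solutions for which $\nu_{\rm eff}/\nu$ stays away from $1$ as $\nu\to0$? In 2D it does not, since the enstrophy of the perturbation decays. Our main result shows that in 3D it does, even near Couette flow.

\begin{theorem}\label{thm-eddy}
For any $\theta>0$ there exist $c,C>0$ with the following property. Fix any $L_1,L_2,L_3>0$. For every sufficiently small $\nu>0$, there exists a smooth time-periodic solution of (\ref{NS})--(\ref{BC}) with zero mean such that
\[
\|\vec u\|_{L^\infty}\le C\sqrt\nu,\qquad \|\nabla\vec u\|_{L^\infty}\le\theta,\qquad \nu_{\rm eff}\ge(1+c)\nu .
\]
Moreover, there are at least $cL_1L_2L_3\nu^{-3/2}$ such solutions, no two of which are translates of each other.
\end{theorem}

The number $L_1L_2L_3\nu^{-3/2}$ is the volume of the box in units of the Kolmogorov length $\sqrt\nu$. By interpolation and (\ref{nueff}), we get the following.

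\begin{corollary}
As $\nu\to0$, the solutions of Theorem \ref{thm-eddy} converge to Couette flow in $H^s$ for every $s<1$, uniformly in time. Their mean square distance from Couette flow in $H^1$ stays bounded below.
\end{corollary}

The solutions in Theorem \ref{thm-eddy} consist of about $\nu^{-1/2}$ layers, each moving with the local speed of the shear. The next theorem describes a single layer. By scaling we may take $\nu=1$.

\begin{theorem}\label{thm-layer}
For any $\theta>0$, equation (\ref{NS}) with $\nu=1$ has a smooth steady solution, periodic in $x$ and $z$, with $\|\nabla\vec u\|_{L^\infty}\le\theta$ and $v\not\equiv0$. If $\bar u(y)$ is the average of $u$ in $x$ and $z$, then $\vec u-\bar u\vec e_1\in H^k$ on the period cell for all $k$, and
\[
\bar u(+\infty)-\bar u(-\infty)<0 .
\]
\end{theorem}

Thus each layer cancels a definite amount of the velocity difference across it. The total difference across the box is prescribed, so the shear between the layers, and with it the stress, must increase.

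The mechanism starts from an idea in \cite{LZ}: a thin defect of the shear acts on long waves as a delta potential, and at the right strength it supports a neutral cat's-eye wave. Here the defect is maintained against viscosity by a streak of short spanwise period. The streak is in turn maintained by the wave, through the instability of Craik \cite{Craik}. The loop closes because of a sign. The eigenvalue problem for the streak turns out to be self-adjoint, and its quadratic form shows that the streak always produces an attractive potential (Lemma \ref{lem-eigen}).

Self-sustained states of this general kind are well known from computation and formal asymptotics. They were found by Nagata \cite{Nagata} and explained by the cycle of rolls, streaks and waves (\cite{HS}, \cite{Waleffe}). States at the Kolmogorov scale were computed in \cite{Deguchi}, \cite{EZ} and \cite{YWH}. The closest precursor of Theorem \ref{thm-eddy} is the formal theory of arrays of such states in \cite{Hall}. Periodic orbits of a body-forced flow at a fixed viscosity were proved with computer assistance in \cite{BBLV}. We know of no earlier proof that an unforced solution near Couette flow exceeds the laminar flux by a factor bounded away from $1$ as $\nu\to0$.

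The results have limits. The constant $c$ is small, and we do not show that $\nu_{\rm eff}/\nu$ is unbounded. We expect the solutions to be unstable. We do not prove Theorem \ref{thm-eddy} between rigid walls, which break the symmetry that holds each layer in place. The inviscid damping problem posed in \cite{LZ} is not addressed here.

The rest of the paper is arranged as follows. In Section 2 we solve the problem in the limit of long waves. In Section 3 we continue this solution to a nondegenerate steady solution of (\ref{NS}) and prove Theorem \ref{thm-layer}. In Section 4 we put the layers together and prove Theorem \ref{thm-eddy}. The constants $C$ are independent of $\epsilon$ in Section 2, of $\mu$ in Section 3 (except in Lemma \ref{lem-nondeg}), and of $d$ in Section 4.

\section{Existence of neutral waves in the long wave limit}

For $\ell,\mu,S>0$, replace $(t,x,y,z)$ by $(St/\mu,\ell x/\mu,\ell y,\ell z)$ and $\vec u$ by $\frac\ell S(u,\mu v,\mu w)$. With $\epsilon=\nu S/(\mu\ell^2)$, equation (\ref{NS}) becomes
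\begin{equation}\label{scaled}
\partial_t\vec u+Sy\partial_x\vec u+Sv\vec e_1+\vec u\cdot\nabla\vec u+\nabla_\mu p=\epsilon\Delta_\mu\vec u,\qquad\nabla\cdot\vec u=0,
\end{equation}
where $\nabla_\mu=(\mu^2\partial_x,\partial_y,\partial_z)$ and $\Delta_\mu=\mu^2\partial_x^2+\partial_y^2+\partial_z^2$. We take the period $2\pi$ in $x$ and $z$. All flows below have the symmetries
\begin{equation}\label{sym}
\vec u(x,y,-z)=(u,v,-w)(x,y,z),\qquad \vec u(-x,-y,z)=(-u,-v,w)(x,y,z).
\end{equation}
We write $[f]$ for the average in $z$ and $\bar f$ for the average in $x$ and $z$. The Fourier transform is normalized by $f=\int\hat f(k)e^{i(nx+\eta y+mz)}dk$, where $k=(n,\eta,m)$ and $dk$ includes the sums over $n$ and $m$. Then $y\partial_x$ becomes $-n\partial_\eta$. Let $\br\eta=(1+\eta^2)^{1/2}$.

In this Section and the next, $S=1$ and the flow is steady. Write
\[
\vec u=\vec s+\sqrt\mu\,\vec b,\qquad \vec s=[\vec u]=(s_1,s_2,0),\qquad \mu\varpi=\partial_ys_1-\mu^2\partial_xs_2 .
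\]
Then (\ref{scaled}) becomes
\begin{align}
y\partial_x\vec b+b_2\vec e_1+\nabla_\mu p-\epsilon\Delta_\mu\vec b&=-\vec s\cdot\nabla\vec b-\vec b\cdot\nabla\vec s-\sqrt\mu\,\big(\vec b\cdot\nabla\vec b-[\vec b\cdot\nabla\vec b]\big),\label{fast}\\
y\partial_x\varpi-\epsilon\Delta_\mu\varpi&=-\vec s\cdot\nabla\varpi-\partial_y[\vec b\cdot\nabla b_1]+\mu^2\partial_x[\vec b\cdot\nabla b_2].\label{slow}
\end{align}
We impose (\ref{slow}) on the modes $n\ne0$, for which
\begin{equation}\label{BS}
(\hat s_1,\hat s_2)=\frac{i\mu(-\eta,n)}{\mu^2n^2+\eta^2}\,\hat\varpi .
\end{equation}
The mean flow is defined by $\bar s_2=0$, $\bar s_1(0)=0$, $\bar s_1'=\mu\bar\varpi$ and
\begin{equation}\label{mean}
\epsilon\bar\varpi=\mu^{-1}\overline{s_1s_2}+\overline{b_1b_2},\qquad\text{so that}\qquad
\epsilon\bar\varpi'=\overline{s_2\varpi}+\partial_y\overline{b_1b_2}.
\end{equation}

Formally, $\vec s\to(0,V(x),0)$ as $\mu\to0$. In the limit we write $(u,v)$ for $(b_1,b_2)$ and recover $b_3$ from $\nabla\cdot\vec b=0$. Set $L=y\partial_x+V\partial_y-\epsilon\Delta_0$. The divergence of (\ref{fast}) gives $-\Delta_0p=2v_x+2V'u_y$, and we obtain the \emph{long wave problem}
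\begin{gather}
Lu=-v,\qquad L\Delta_0v=V'(u_{yy}-u_{zz}),\label{LW1}\\
L\varpi=-\partial_y\big(\partial_x[u^2]+\partial_y[uv]\big),\qquad V_n=i\pi\sgn(n)\,\hat\varpi(n,0).\label{LW2}
\end{gather}
Here $V=\sum_{n\neq0}V_ne^{inx}$. Only the derivative of $\bar\varpi$ occurs, and it is given by (\ref{mean}) with $s_2=V$.

We shall solve this problem for small $\epsilon$. The first lemma concerns the eigenvalue problem that appears at $\epsilon=0$. Let $E$ be the space of odd functions with $\|a\|_E=\|\br\eta^{9/4}a\|_{L^1}<\infty$. Put $\psi=1-\eta^2$, and for $a\in E$ define
\begin{gather*}
P(\eta)=\int_\eta^\infty\psi a,\qquad \mathcal Ma=\eta P+\psi\int_0^\eta\Big(ta-\frac{P}{\br t^2}\Big)dt,\\
\mathcal K=\br\eta^{-6}\mathcal M,\qquad I(a)=4\pi\int_0^\infty\eta aP\,d\eta .
\end{gather*}

\begin{lemma}\label{lem-eigen}
The operator $\mathcal K$ is compact on $E$ and has real spectrum. Its largest eigenvalue $1/\lambda$ is positive and algebraically simple. The real eigenfunction satisfies $I(a)>0$.
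\end{lemma}

\begin{proof}
Let $\phi=\eta-\psi\arctan\eta$. By Fubini's theorem, for $\eta>0$,
\begin{equation}\label{kernel}
\mathcal Ma(\eta)=\psi(\eta)\int_0^\eta\phi a+\phi(\eta)\int_\eta^\infty\psi a .
\end{equation}
The kernel $\phi(\min\{\eta,t\})\psi(\max\{\eta,t\})$ is symmetric, continuous and $O(\br\eta^2\br t^2)$. So $\mathcal K$ is compact on $E$, maps $E$ into $L^2(\br\eta^6d\eta)\subset E$, and is self-adjoint on that Hilbert space. The kernel is positive on $(0,1)^2$, so there is a positive eigenvalue.

If $a=\lambda\mathcal Ka$, the two integrals in (\ref{kernel}) solve a linear system of two first order ODEs, and the first integral vanishes at $\eta=0$. Thus the eigenspace is one-dimensional. Finally, integration by parts gives
\[
0<\frac1\lambda\int_0^\infty\br\eta^6a^2=\int_0^\infty a\,\mathcal Ma=\frac{I(a)}{2\pi}-\int_0^\infty\frac{P^2}{\br\eta^2},
\]
so $I(a)>0$.
\end{proof}

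The next lemma controls the viscous critical layer. Let $\delta=\epsilon^{1/3}\le1$. For $n\ne0$ put
\[
R_n=\frac{|n|^{1/3}}{\delta},\qquad \rho_n=\Big(1+(\eta\sgn n)_++\frac{|\eta|}{R_n}\Big)^{5/4},\qquad\sigma_n=\frac{\rho_n}{\br\eta}.
\]
Let $T$ denote either $-n\partial_\eta+\epsilon\eta^2$ or $-n\partial_\eta+\epsilon\br\eta^2$, acting on tempered functions. In this Section $\|\cdot\|_p$ is the $L^p$ norm in $\eta$.

\begin{lemma}\label{lem-T}
For $\omega=\rho_n$ or $\sigma_n$, and $0\le r\le2$,
\begin{gather*}
|n|\,\|\omega h\|_\infty\le C\|\omega Th\|_1,\qquad \|\br\eta^r\omega h\|_1\le C\delta^{-1-r}|n|^{(r-2)/3}\|\omega Th\|_1,\\
|n|\,\|\rho_n\br\eta^{-2}h\|_1\le C\|\sigma_nTh\|_1 .
\end{gather*}
The same estimates hold, uniformly in $N$, if all weights are multiplied by $e_N=\min\{e^{\epsilon|n+\eta|/2},N\}$.
\end{lemma}

\begin{proof}
Let $n>0$ and $R=R_n$. Then
\[
|h(\eta)|\le\frac1n\int_\eta^\infty e^{-D}|Th(s)|\,ds,\qquad D=\frac\epsilon n\int_\eta^st^2dt\ge\frac{(s-\eta)^3}{12R^3}.
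\]
For $\eta\le s$ we have $\omega(\eta)\le C\omega(s)(1+(s-\eta)/R)^2\le C\omega(s)e^{D/4}$. Also $e_N(\eta)\le e_N(s)e^{D/2}$, since $e_N$ decreases in $\eta$ only where $\eta<-n$. The remaining factor $e^{-D/4}$ gives the first estimate, and also $\epsilon\|\eta^2\omega h\|_1\le C\|\omega Th\|_1$. The second estimate follows by splitting the integral at $|\eta|=R$. The third follows from
\[
\int_{-\infty}^s\rho_n(\eta)\br\eta^{-2}e^{-D/2}d\eta\le C\sigma_n(s).
\]
Indeed, both sides are at most of order $\br s^{1/4}$ for $s>0$ and $\rho_n(s)/\br s$ for $s<0$, and $\sigma_n(s)$ is of exactly these orders.
\end{proof}

Define
\begin{equation}\label{W}
\Lambda=1+|n|+|\eta|+|m|,\qquad W=e^{\epsilon|n+\eta|/4+|m|}\Big(\frac{\delta^{-1/2}}4\Big)^{|n|}\Lambda^{20}.
\end{equation}
We call $(u,v,\varpi)$ \emph{admissible} if it has the symmetries induced by (\ref{sym}), and $\Lambda^{-1}W(\hat f,n\partial_\eta\hat f)\in L^2(dk)$ for $f=u,v,\varpi-\bar\varpi$.

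\begin{lemma}\label{lem-LW}
For small $\epsilon$, the problem (\ref{LW1})--(\ref{LW2}) has a solution with $V_1\ne0$ and $(u,v)=(u(x,y),v(x,y))\cos z\not\equiv0$. It is admissible, even with $\Lambda^{20}$ replaced by any power of $\Lambda$. The linearized problem at this solution has no nonzero admissible solution.
\end{lemma}

\begin{proof}
We divide the proof into several steps.

Step 1: The equations in Fourier variables. Let
\[
\Theta=\varpi-\tfrac12[u^2]_{yy},\qquad g=[u_y^2+u_z^2].
\]
From $Lu=-v$ we get $L(\frac12[u^2])=-[uv]-\epsilon g$. Since $\partial_y^2L=L\partial_y^2+2\partial_x\partial_y$, the equations for $\varpi$ are equivalent to
\[
L\Theta=\epsilon g_{yy},\qquad\epsilon\bar\Theta'=\overline{V\Theta}-\epsilon\bar g' .
\]
Moreover $\hat\Theta(n,0)=\hat\varpi(n,0)$.

Drop the factor $\cos z$, so that $g=\frac12(u_y^2+u^2)$. Put
\[
V_n=\epsilon A_n,\quad \hat u(0,\cdot)=u_0,\quad\hat v(n,\cdot)=\epsilon\br\eta^{-2}q_n,\quad \hat g(n,\cdot)=g_n,
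\]
and for $n\ne0$ put $\hat u(n,\cdot)=\epsilon u_n$ and $\hat\Theta(n,\cdot)=\epsilon\vartheta_n$. By symmetry, $A_n=i\alpha_n$ and $u_0=ia$, with $\alpha_n$ and $a$ real and odd. Let $\sum'$ run over $l+j=n$ with $l,j\ne0$. For $n\ne0$ the equations are
\begin{align}
Tu_n&=-\br\eta^{-2}q_n-i\eta A_nu_0-i\epsilon\eta{\sum}'A_ju_l,\label{a}\\
Tq_n&=-in\psi A_nu_0-i\epsilon\eta A_nq_0-i\epsilon{\sum}'A_j(j\psi u_l+\eta q_l),\label{b}\\
\br\eta^2q_0&=-i\sum_{l\ne0}A_{-l}(\eta q_l-l\psi u_l),\label{c}\\
\br\eta^2u_0&=-\br\eta^{-2}q_0-i\epsilon\eta\sum_{l\ne0}A_{-l}u_l,\label{d}\\
T\vartheta_n&=i\eta A_ng_0-\eta^2g_n-\epsilon A_n\sum_{l\ne0}A_{-l}\vartheta_l-i\epsilon\eta{\sum}'A_j\vartheta_l,\label{e}\\
A_n&=i\pi\sgn(n)\,\vartheta_n(0).\label{f}
\end{align}

Fix $M\in[\delta^{-1/2}/4,\delta^{-1/2}]$. All sequences indexed by $n\ne0$ are measured in $\ell^1$ with the weight $M^{|n|-1}$. We let $(u_0,A)$ range over a bounded set. For nonzero $l$, $j$ and $n=l+j$ we claim that
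\begin{equation}\label{weights}
\frac{|l|+|j|}{|n|}M^{|n|-1}\rho_n(\eta+\eta')\le C\delta^{-3/4}M^{|l|-1}\rho_l(\eta)\,M^{|j|-1}\rho_j(\eta').
\end{equation}
If $lj>0$, then $\rho_n(\eta+\eta')\le\rho_l(\eta)\rho_j(\eta')$ and only one factor $M$ is lost. If $lj<0$, we may assume $|j|<|l|$. Then
\[
\rho_n(\eta+\eta')\le C\rho_n(\eta)\br{\eta'}^{5/4}\le C|j|\delta^{-5/4}\rho_l(\eta)\rho_j(\eta'),
\]
while the powers of $M$ gain the factor $M^{1-2|j|}$. This proves (\ref{weights}).

Step 2: We solve (\ref{a})--(\ref{c}) for given $(u_0,A)$. Set
\[
N_n=\|\rho_nTu_n\|_1+|n|^{-1}\|\sigma_nTq_n\|_1,\qquad h_n=|nu_n|+\br\eta^{-1}|q_n| .
\]
By Lemma \ref{lem-T}, for $0\le r\le2$,
\begin{equation}\label{h}
\|\rho_nh_n\|_\infty\le CN_n,\qquad\|\br\eta^r\rho_nh_n\|_1\le C|n|\delta^{-1-r}N_n .
\end{equation}
First omit the terms with an explicit factor $\epsilon$, and solve (\ref{b}) and then (\ref{a}). Lemma \ref{lem-T} gives $N_n\le C|A_n|\|u_0\|_E$.

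By (\ref{h}) with $r=1$ and (\ref{weights}) with $\eta'=0$, the sums $\sum'$ define operators of norm at most $C\epsilon\delta^{-2}\delta^{-3/4}=C\delta^{1/4}$. By (\ref{c}) we have $|q_0|\le C\sum|A_l|h_l$, so the term containing $q_0$ has norm at most $C\epsilon\delta^{-9/4}$. In such sums, powers of $l$ are harmless because $|A_l|N_l$ carries the factor $M^{2-2|l|}$. A Neumann series now gives the unique solution. It differs from the first approximation by $O(\delta^{1/4})\|u_0\|_E$.

Step 3: The equation for the streak. Insert this solution in the right side of (\ref{d}), and write (\ref{d}) as $u_0=Gu_0$. Then
\begin{equation}\label{G}
|Gu_0|\le C\sum_{l\ne0}|A_l|\big(\br\eta^{-4}h_l+\epsilon\br\eta^{-1}|u_l|\big).
\end{equation}
By (\ref{h}), $G$ is bounded on $E$. The second term in (\ref{G}) contributes $O(\delta^{3/4})$, and the terms with $|l|\ge2$ contribute $O(M^{-2})$. Splitting at $|\eta|=1/\delta$ and using $\br\eta^{5/4}\le CR_l^{5/4}\rho_l$, we also get
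\begin{equation}\label{G2}
\|\br\eta^{13/4}Gu_0\|_1\le C\delta^{-1/4}\|u_0\|_E .
\end{equation}

For $n=1$, the kernel of $T^{-1}$ differs from that of $\int_\eta^\infty ds$ by at most $C\delta^{1/4}(\br\eta+\br s)^{1/4}$. Hence, up to errors of size $C(\delta\br\eta)^{1/4}\|u_0\|_E$, the first approximation is
\[
q_1=i\alpha_1P,\qquad u_1=i\alpha_1\int_\eta^\infty\Big(ta-\frac P{\br t^2}\Big)dt .
\]
We have $(u_{-1},q_{-1})(\eta)=-(u_1,q_1)(-\eta)$, and $P$ is even. With these values (\ref{c}) gives $\br\eta^2q_0=-2i\alpha_1^2\mathcal Ma$. The errors are integrable against $\br\eta^{9/4-4}$. Therefore
\begin{equation}\label{red1}
G=2\alpha_1^2\mathcal K+O(\delta^{1/4})\quad\text{as operators on }E .
\end{equation}

Step 4: The equation for the wave. In $g_n$ with $n\ne0$ we use $Gu_0$ in place of $u_0$. Together with $u_0=Gu_0$, this gives an equivalent system. Note that $\rho_n(\eta+\eta')\le C\rho_n(\eta)\br{\eta'}^{5/4}$. By (\ref{weights}), (\ref{h}) and (\ref{G2}), for $0\le r\le1$,
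\begin{equation}\label{g}
\sum_{n\ne0}M^{|n|-1}\|\br\eta^r\rho_ng_n\|_1\le C\big(\epsilon\delta^{-2-r}+\epsilon\delta^{-2-1/4}+\epsilon^2\delta^{-4-r-3/4}\big).
\end{equation}
The first two terms come from products of $Gu_0$ and $u_n$, and the last from products of $u_l$ and $u_j$. Similarly $g_0=g^*+O(\delta^{3/4})$ in $L^1(\br\eta^{5/4}d\eta)$, where $g^*$ is the part quadratic in $u_0$. In this space $g^*$ is bounded by $C\|u_0\|_E^2$.

Measure $\vartheta_n$ by $\|\sigma_nT\vartheta_n\|_1$. The first two terms on the right of (\ref{e}) are bounded, by (\ref{g}) with $r=1$. The last two are operators of norm $O(\delta^{1/4})$, as in Step 2. So (\ref{e}) has a unique solution.

For $n>0$, the value $\vartheta_n(0)$ depends only on the right side of (\ref{e}) for $\eta>0$. There $\eta^2\le C\br\eta^{3/4}\rho_n$. By (\ref{g}) with $r=3/4$, the term $\eta^2g_n$ contributes $O(\delta^{1/4})$. Thus
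\[
\vartheta_n(0)=\frac{iA_n}n\int_0^\infty\eta g^*d\eta+O(\delta^{1/4}),
\]
with the error measured in the weighted $\ell^1$ norm. Differentiating the definition of $g$ gives $\eta g^*=-(\eta a)*(\psi a)$. So $\int_0^\infty\eta g^*=-I(a)/2\pi$, and (\ref{f}) becomes
\begin{equation}\label{red2}
\alpha_n=\frac{I(a)}{2n}\alpha_n+O(\delta^{1/4}),\qquad n\ge1 .
\end{equation}

Step 5: Existence. The errors in (\ref{red1}) and (\ref{red2}) are convergent series of multilinear maps, so they are also small in $C^1$. Use $a\in E$ and $(M^{n-1}\alpha_n)\in\ell^1$ as unknowns. Without the errors, the equations do not depend on $\epsilon$. By Lemma \ref{lem-eigen} they have the solution
\[
2\alpha_1^2=\lambda,\qquad a=\lambda\mathcal Ka,\qquad I(a)=2,\qquad\alpha_n=0\quad(n\ge2).
\]
The derivative at this point is Fredholm of index zero. An element of its kernel satisfies
\[
(1-\lambda\mathcal K)\dot a=4\alpha_1\dot\alpha_1a/\lambda,\qquad I'(a)\dot a=0,\qquad(1-1/n)\dot\alpha_n=0\quad(n\ge2).
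\]
The eigenvalue is algebraically simple, so $\dot\alpha_1=0$ and $\dot a$ is a multiple of $a$. Since $I'(a)a=4$, we get $\dot a=0$. The implicit function theorem, with $M=\delta^{-1/2}$, gives the solution.

Step 6: Regularity. The weight $e_N(n,\eta)$ is submultiplicative, and $e_N(n,0)\le2^{|n|}$. So Steps 2--4 can be repeated with the extra weight $e_N$ and with $M=\delta^{-1/2}/2$. By (\ref{G}), the part of $\|e_Nu_0\|_E$ coming from $|\eta|>B$ is at most $C(B^{-3/4}+\delta^{3/4})\|e_Nu_0\|_E$. Taking $B$ large, we bound $\|e_Nu_0\|_E$ independently of $N$.

Let $N\to\infty$. The $L^\infty$ bounds of Lemma \ref{lem-T} show that all unknowns decay like $e^{-\epsilon|n+\eta|/2}(\delta^{-1/2}/2)^{-|n|}$, up to powers of $\Lambda$. The equations give the same for their derivatives $n\partial_\eta$. This proves admissibility with every power of $\Lambda$.

Step 7: Nondegeneracy. Take an admissible solution of the linearized problem. Its modes $|m|\le1$ form a closed system. They have finite norms with $M=\delta^{-1/2}/4$, so they vanish by Steps 2--5.

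Each mode $m\ge2$ solves (\ref{LW1}) with the fixed $V$. The energy estimates for the two equations give
\[
\epsilon m\|\nabla_{y,z}u\|_{L^2}\le\|v\|_{L^2},\qquad\epsilon m^3\|v\|_{L^2}\le\|V'\|_{L^\infty}\|\nabla_{y,z}u\|_{L^2}.
\]
Since $\|V'\|_{L^\infty}\le C\epsilon$, the mode vanishes if $m>C\epsilon^{-1/4}$. For the remaining $m$, the substitution $y\to y/m$ gives the case $m=1$, with $(\epsilon,A)$ replaced by $(m^3\epsilon,A/m)$. Here $m^3\epsilon\le C\epsilon^{1/4}$ is small. So (\ref{red1}) gives $a=(m^{-2}\lambda\mathcal K+o(1))a$. By the choice of $\lambda$, the operators $1-m^{-2}\lambda\mathcal K$ are uniformly invertible for $m\ge2$. Hence these modes vanish too.
\end{proof}

\section{Existence of steady layers}

In this Section we fix a small $\epsilon$ and solve (\ref{fast})--(\ref{mean}) for small $\mu>0$. The limit $\mu\to0$ is singular, because the viscosity in $x$ disappears while the nonlinear term contains $\partial_x$. The factor $e^{\epsilon|n+\eta|/4}$ in $W$ recovers this derivative. It amounts to a complex shift of $y$, and is similar to the gliding analytic norms of \cite{MV}.

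Let
\[
\kappa=1+\mu|n|+|m|,\qquad K=\kappa+|\eta|,\qquad\gamma=\frac{1+|n|}\kappa,\qquad\mathfrak d=|n|+K^2 .
\]
Note that $\mu\gamma\le1$ and $K\le C\Lambda^{-1/2}\mathfrak d$. For a vector field put $N(\vec f)=\gamma|\hat f_1|+|\hat f_2|+|\hat f_3|$.

The unknown is $X=(\vec b,\varpi-\bar\varpi)$, where $\nabla\cdot\vec b=0$. Define its size at frequency $k$ by
\[
|X|=N(\vec b)\quad(m\ne0),\qquad|X|=\gamma^{1/2}|\hat\varpi|/K\quad(m=0,\ n\ne0).
\]
The size $|F|$ of a pair $F=(\vec f,\varphi)$ of right sides in (\ref{fast})--(\ref{slow}) is defined in the same way. Set
\[
\|X\|=\big\|W(\mathfrak d|X|+|y\partial_xX|)\big\|_{L^2(dk)},\qquad\|F\|_*=\big\|W|F|\big\|_{L^2(dk)} .
\]
Let $\|X\|_-$ be $\|X\|$ with $W$ replaced by $\Lambda^{-1/2}W$. We write (\ref{fast})--(\ref{mean}) as $X=\mathcal R_\mu\mathcal N_\mu(X)$. Here $\mathcal N_\mu$ is the pair of right sides and $\mathcal R_\mu$ inverts the left sides.

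\begin{lemma}\label{lem-R}
$\|\mathcal R_\mu F\|\le C\|F\|_*$ for $0\le\mu\le1$.
\end{lemma}

\begin{proof}
Let $\kappa_0^2=\mu^2n^2+m^2$, $K_0^2=\kappa_0^2+\eta^2$ and $T=-n\partial_\eta+\epsilon K_0^2$. Suppose $n\ne0$. Conjugating $T$ by $e^{\epsilon|n+\eta|/4}$ adds $\frac\epsilon4n\sgn(n+\eta)$ to $\epsilon K_0^2$. The added term is negative only where $|\eta|\ge|n|$, so the sum is at least $c\mathfrak d$. The kernel of the conjugated inverse is therefore bounded by
\[
\frac1{|n|}\exp\Big(-\frac c{|n|}\Big|\int_\eta^s\mathfrak d\Big|\Big).
\]
Since $\mathfrak d\ge|n|$, half of the exponent absorbs any fixed power of $1+|s-\eta|$. Schur's test and the equation give, for $j=0,1$ and each $(n,m)$,
\begin{equation}\label{Test}
\big\|WK^{-j}(\mathfrak d|h|+|n\partial_\eta h|)\big\|_{L^2_\eta}\le C\|WK^{-j}Th\|_{L^2_\eta}.
\end{equation}
This proves the estimate for $\varpi$.

For $m\ne0$, put $q=K_0^2\hat b_2$ and $\zeta=m\hat b_1-\mu^2n\hat b_3$. Eliminating the pressure gives
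\begin{gather}
Tq=\kappa_0^2\hat f_2-\eta(n\hat f_1+m\hat f_3),\qquad T\zeta=-m\hat b_2+m\hat f_1-\mu^2n\hat f_3,\label{qz}\\
\kappa_0^2\hat b_1=m\zeta-\mu^2n\eta\hat b_2,\qquad\kappa_0^2\hat b_3=-n\zeta-m\eta\hat b_2.\label{qz2}
\end{gather}
Let $Q=q/(\kappa_0K_0)$ and $Z=n\zeta/\kappa_0^2$. Then
\[
N(\vec b)\le C(|Q|+|Z|),\qquad|Tq|\le C\kappa_0K_0|F|,\qquad|TZ|\le C(|nQ|+|F|).
\]
Apply (\ref{Test}) first to $q$ and then to $Z$. The bound on $y\partial_x\vec b$ follows by differentiating (\ref{qz2}) in $\eta$.

For $n=0$, the pair $\epsilon K_0^2(\hat b_2,\hat b_3)$ is an orthogonal projection of $(\hat f_2,\hat f_3)$, and $\epsilon K_0^2\hat b_1=\hat f_1-\hat b_2$. The estimate follows directly.
\end{proof}

Split $\vec s=\bar s_1\vec e_1+\vec s^{\,o}+\vec s^{\,i}$, where $\vec s^{\,o}$ contains the frequencies with $n\ne0$, $\mu|n|\le1$ and $|\eta|\le1$. We call
\begin{equation}\label{principal}
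s_2^o\partial_y\vec b,\qquad b_1\partial_xs_2^o\,\vec e_2,\qquad s_2^o\partial_y\varpi,\qquad\partial_y[\vec b\cdot\nabla b_1]
\end{equation}
the principal terms of $\mathcal N_\mu$. In the third one, $\bar\varpi'$ is given by (\ref{mean}) with $s_2^o$ in place of $s_2$. These are exactly the terms of the long wave problem, with $s_2^o$ in place of $V$.

\begin{lemma}\label{lem-N}
$\mathcal N_\mu$ is a sum of bilinear and trilinear maps. The principal ones are bounded in $\|\cdot\|_*$ by
\[
C\prod\|X_i\|_-+C\mu^{1/3}\prod\|X_i\| ,
\]
and all the others by $C\mu^{1/3}\prod\|X_i\|$.
\end{lemma}

\begin{proof}
By (\ref{BS}), we have
\begin{equation}\label{inner}
N(\vec s^{\,i})\le C\mu\gamma^{1/2}|X|\le C\sqrt\mu\,|X| .
\end{equation}
On the support of $\vec s^{\,o}$ we have $K\sim1$ and $\gamma\sim|n|$. Let $x_n$ be the contribution to $\|X\|$ of the frequencies $(n,\eta,0)$ with $|\eta|\le1$. The embedding $H^1(-1,1)\subset L^\infty$ and (\ref{BS}) give
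\begin{equation}\label{outer}
\|W\hat s_2^o\|_{L^1_\eta}\le C|n|^{-3/2}x_n,\qquad\|W\hat s_1^o\|_{L^1_\eta}\le C\mu|\log\mu|\,|n|^{-3/2}x_n .
\end{equation}

If $\Lambda(k')\le\Lambda(k)$, then $W(k+k')\le CW(k)W(k')\Lambda(k')^{-20}$. Each of $\gamma,K,\mathfrak d,\Lambda$ changes between $k$ and $k+k'$ by a factor of at most $C\Lambda(k')^2$. So in a product we need only count the derivatives and weights falling on the factor of higher frequency, and we may evaluate them at $k$ or at $k+k'$. The other factor goes into $L^1$ in Young's inequality, with powers of $\Lambda$ to spare. When $\vec s^{\,o}$ occurs we put it in $L^1_\eta$, using (\ref{outer}), and its partner in $L^2_\eta$.

(i) For two vector fields, $N(\vec a\cdot\nabla\vec a')$ costs at most $|n|+K$ times $N$ of the higher factor. This is clear if $\vec a'$ is the higher one. Otherwise use $\max\{\gamma,\gamma^{-1}\}\le C(|n|+K)$. By (\ref{inner}), the terms of (\ref{fast}) containing $\sqrt\mu$ or $\vec s^{\,i}$ are $O(\sqrt\mu)$.

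(ii) Let $\vec f=[\vec b\cdot\nabla\vec b]$. The size of $\partial_yf_1$ in (\ref{slow}) is at most $\gamma^{-1/2}N(\vec f)$. The size of $\mu^2\partial_xf_2$ is at most $\sqrt\mu N(\vec f)$. Both are controlled by (i), because for $m=0$ and $n\ne0$,
\[
\gamma^{-1/2}(|n|+K)\le C(\Lambda^{-1/2}+\sqrt\mu)\,\mathfrak d .
\]

(iii) Consider the first three terms in (\ref{principal}). If $s_2^o$ is the lower factor, they cost $K\le C\Lambda^{-1/2}\mathfrak d$. If it is the higher factor, they cost at most $|n|$, which (\ref{outer}) reduces to $|n|^{-1/2}$.

The terms containing $s_1^o$, including $\partial_ys_2^o=-\partial_xs_1^o$, cost $\mu|\log\mu|\mathfrak d$ if $s_1^o$ is the lower factor. Otherwise they cost $\mu|\log\mu||n|^{1/2}\le\sqrt\mu|\log\mu|$. By (\ref{inner}), the term $\vec s^{\,i}\cdot\nabla\varpi$ costs $\sqrt\mu\,\mathfrak d$.

(iv) In the means (\ref{mean}) the two factors have opposite $(n,m)$, so powers of $n$ and $m$ can be moved to the lower factor. Hence $\|W\widehat{\bar\varpi'}\|_{L^2}$ obeys the stated bilinear bounds. By (\ref{inner}) and (\ref{outer}) we also have $\|W\hat{\bar\varpi}\|_{L^1}\le C|\log\mu|\|X\|^2$.

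Write $\bar s_1=y\tilde s$, where $\tilde s(y)=\mu\int_0^1\bar\varpi(ty)dt$. Since $W(0,\eta,0)$ increases with $|\eta|$, we get $\|W\hat{\tilde s}\|_{L^1}\le C\mu|\log\mu|\|X\|^2$. The norm of $X$ controls $y\partial_xX$. So the terms $\bar s_1\partial_x\vec b$, $\bar s_1\partial_x\varpi$ and $b_2\bar s_1'\vec e_1$ are $O(\mu|\log\mu|)$.
\end{proof}

We can now prove Theorem \ref{thm-layer}.

\begin{proof}[Proof of Theorem \ref{thm-layer}]
Let $X_*$ be the solution in Lemma \ref{lem-LW}. We use the following consequence of (\ref{BS}). If $\mu\to0$ and $\hat\varpi(n,\cdot)$ converges uniformly near $0$, then the measures $\hat s_2^o(n,\eta)d\eta$ stay bounded and concentrate at $\eta=0$, with limiting mass $i\pi\sgn(n)\hat\varpi(n,0)$. Their convolutions with a convergent sequence in $L^2$ therefore converge in $L^2$.

It follows that $\mathcal R_\mu\mathcal N_\mu(X_*)\to X_*$ on bounded sets of frequencies. Lemmas \ref{lem-R} and \ref{lem-N} also hold with $\Lambda^{21}$ in $W$, which controls the tails. Thus
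\[
\|X_*-\mathcal R_\mu\mathcal N_\mu(X_*)\|\to0\quad\text{as }\mu\to0 .
\]

Let $D_\mu=\mathcal R_\mu\mathcal N_\mu'(X_*)$. We claim that $1-D_\mu$ is uniformly invertible for small $\mu$. For fixed $\mu>0$ we have $\mathfrak d\ge c_\mu\Lambda^2$. The principal terms lose at most one derivative and contain a fixed factor vanishing at $|y|=\infty$, so they give a compact operator. The other terms are small. Hence $1-D_\mu$ is Fredholm of index zero, and it suffices to rule out a sequence with
\[
\mu_j\to0,\qquad\|h_j\|=1,\qquad\|h_j-D_{\mu_j}h_j\|\to0 .
\]

By Lemma \ref{lem-N}, the frequencies $\Lambda>B$ of either factor contribute $O(B^{-1/2})+o(1)$ to $\mathcal N'_{\mu_j}(X_*)h_j$. Each mode of $\hat h_j$ with $n\ne0$ is bounded in $H^1(\mathbb R)$ and has uniformly small tails. Along a subsequence, these modes converge in $L^2$ and uniformly.

The principal terms that force the modes $n=0$ of $\vec b$ involve only modes $n\ne0$ of $h_j$. So the modes $n=0$ of $h_j$ converge in $L^2$ as well, and then all principal terms converge. The limit is an admissible solution of the linearized long wave problem, and it is zero by Lemma \ref{lem-LW}. Hence $\|\mathcal N'_{\mu_j}(X_*)h_j\|_*\to0$ and $\|h_j\|\to0$, a contradiction.

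The maps $\mathcal R_\mu\mathcal N_\mu$ are polynomials with uniformly bounded coefficients. The contraction principle gives a solution $X_\mu$ with $\|X_\mu-X_*\|\to0$, and the linearization at $X_\mu$ is invertible.

Let $\vec u_*=\vec h_*+\bar u_*\vec e_1$ be the corresponding steady solution of (\ref{scaled}), where $\vec h_*$ has zero mean in $(x,z)$. Then $\vec h_*\in H^k$ for all $k$, and $\epsilon\bar u_*'=\overline{h_{*1}h_{*2}}\in L^1$. Multiplying the equation for $\vec h_*$ by $(\mu^{-2}h_{*1},h_{*2},h_{*3})$ gives $\int(1+\bar u_*')\bar u_*'\,dy<0$. Therefore
\begin{equation}\label{J}
J:=\bar u_*(+\infty)-\bar u_*(-\infty)<0 .
\end{equation}
In the original variables, the gradient of the perturbation is the gradient $(\mu\partial_x,\partial_y,\partial_z)$ of $(u_*,\mu v_*,\mu w_*)$. By (\ref{inner}), (\ref{outer}) and (iv) above, it is $O(\sqrt\mu)$ in $L^\infty$. We choose $\mu$ so that it is less than $\theta/2$. This proves the theorem.
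\end{proof}

For the next Section we need the nondegeneracy in a Sobolev space. From now on $\mu$ is fixed.

\begin{lemma}\label{lem-nondeg}
Let $\vec h\in H^4$ be divergence free, satisfy (\ref{sym}) and have zero mean in $(x,z)$. Let $\epsilon\dot U=\int_0^y(\overline{h_{*1}h_2}+\overline{h_1h_{*2}})$. If $\vec h+\dot U\vec e_1$ solves the steady equation (\ref{scaled}) linearized at $\vec u_*$, then $\vec h=0$.
\end{lemma}

\begin{proof}
It suffices to show that $\vec h$ has finite norm $\|\cdot\|$. The bounded weight $W_N=\min\{W,N\}$ is submultiplicative, and $|\partial_\eta\log W_N|\le C$. Make the energy estimate for $\vec H=W_N\vec h$, with $W_N$ acting as a Fourier multiplier.

The commutators of $W_N$ with $y\partial_x$ and $\bar u_*\partial_x$ are bounded by $C\|\partial_x\vec H\|_{L^2}$, since $W\widehat{\bar u_*'}\in L^1$. The products of $\vec h_*$ and $\vec h$ are estimated in divergence form, using $W\hat{\vec h}_*\in L^1$. For the terms with $\dot U$, write $\dot U\partial_x\vec h_*=(\dot U/y)\,y\partial_x\vec h_*$. As in (iv) above, the transforms of $\dot U/y$ and $\dot U'$, with the weight $W_N$, are bounded in $L^1$ by $C\|\vec H\|_{H^1}$. Altogether,
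\[
\|\nabla\vec H\|_{L^2}^2\le C\|\vec H\|_{H^1}\|\vec H\|_{L^2},
\]
with $C$ independent of $N$. The high frequencies on the right can be absorbed, so $\|\vec H\|_{H^1}\le C\|\vec h\|_{L^2}$.

Let $N\to\infty$. The right sides of the linearized equations (\ref{fast})--(\ref{slow}) then have finite norm $\|\cdot\|_*$, and Lemma \ref{lem-R} applies. Since the linearization at $X_\mu$ is invertible, $\vec h=0$.
\end{proof}

\section{Time-periodic flows and eddy viscosity}

In this Section we place one layer at each height $y\in d\mathbb Z$, for large $d$. Consider (\ref{scaled}) with parameters $(\epsilon',\mu')$ near $(\epsilon,\mu)$ and with
\[
S=1+J/d,\qquad\vec u(t,x,y+d,z)=\vec u(t,x-Sdt,y,z).
\]
We look for solutions with the symmetries (\ref{sym}) and the time period $\tau=2\pi/(Sd)$. The second symmetry then holds about the center of every layer. Below, $o(1)$ refers to the limit $d\to\infty$, $(\epsilon',\mu')\to(\epsilon,\mu)$.

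Sobolev norms are taken over the cell $|y|<d/2$, and $L^2_t$ norms are averages over one period. For fields with zero mean in $(x,z)$, let
\[
\mathbf X=L^\infty_tH^3\cap L^2_tH^4,\qquad\mathbf Y=L^2_tH^2 .
\]

\begin{lemma}\label{lem-periodic}
For $\vec f\in\mathbf Y$, the equation
\[
(\partial_t+Sy\partial_x-\epsilon'\Delta_{\mu'})\vec h+Sh_2\vec e_1+\nabla_{\mu'}p=\vec f,\qquad\nabla\cdot\vec h=0,
\]
has a unique $\tau$-periodic solution $\vec h=\mathcal R\vec f$, and
\[
\|\vec h\|_{\mathbf X}+\|p\|_{L^2_tH^3}+\|(\partial_t+Sy\partial_x)\vec h\|_{\mathbf Y}\le C\|\vec f\|_{\mathbf Y}.
\]
The same estimate holds for $\tau$-periodic solutions on the whole line $y\in\mathbb R$, with any $S$ near $1$.
\end{lemma}

\begin{proof}
In the homogeneous problem, a Fourier mode has the frequency $(n,\eta-Snt,m)$. Its components $q$ and $\zeta$ solve the time-dependent form of (\ref{qz}), as in \cite{Kelvin}. We have $\kappa_0\ge\mu'$ and $K_0(0)/K_0(t)\le C(1+t)$. So the inviscid growth is polynomial in $t$, uniformly in the frequency, while viscosity gives the factor $e^{-\epsilon'\mu'^2t}$. Duhamel's formula from $t=-\infty$ gives the periodic solution and its bound in $L^\infty_tL^2$.

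The commutator of $\partial_y$ with $y\partial_x$ is $\partial_x$. So the energy estimate in $H^3$ gives
\[
\frac d{dt}\|\vec h\|_{H^3}^2+c\|\vec h\|_{H^4}^2\le C\|\vec h\|_{L^2}^2+C\|\vec f\|_{H^2}^2,
\]
in a norm with the weight $\mu'^{-2}$ on the first component. This bounds $\|\vec h\|_{\mathbf X}$. The other bounds follow from $\Delta_{\mu'}p=\nabla\cdot\vec f-2S\partial_xh_2$ and the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-eddy}]
Step 1: The mean flow. Write $\vec u=\vec h+\bar u\vec e_1$, where $\vec h$ has zero mean in $(x,z)$. Then $\bar u$ is the odd, $d$-periodic and $\tau$-periodic solution of
\[
\partial_t\bar u-\epsilon'\partial_y^2\bar u=-\partial_y\overline{h_1h_2}.
\]
Let $U$ and $\Sigma$ be the time averages of $\bar u$ and $\overline{h_1h_2}$. Then
\begin{equation}\label{U}
\epsilon'U'=\Sigma-\frac1d\int_{-d/2}^{d/2}\Sigma,\qquad U(0)=0,\qquad\|U\|_{W^{3,\infty}}\le C\|\vec h\|_{\mathbf X}^2 .
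\end{equation}
The time frequencies of $\bar u-U$ are at least $Sd$. By Fourier series in $t$, and then by the equation,
\begin{equation}\label{osc}
\|\bar u-U\|_{L^2_tH^4}+\|\bar u-U\|_{L^\infty_tH^2}\le Cd^{-1/2}\|\vec h\|_{\mathbf X}^2 .
\end{equation}
It remains to solve $\vec f=\mathcal N(\mathcal R\vec f)$ in $\mathbf Y$, where
\[
\mathcal N(\vec h)=-\vec h\cdot\nabla\vec h+\overline{\vec h\cdot\nabla\vec h}-\bar u\partial_x\vec h-h_2\partial_y\bar u\,\vec e_1 .
\]
This is a polynomial map from $\mathbf X$ to $\mathbf Y$, with coefficients bounded independently of $d$.

Step 2: The approximate solution. For a cutoff $\chi(y)$, define
\[
\mathcal C_\chi\vec h=\chi\vec h-\chi'(\partial_x,0,\partial_z)(\partial_x^2+\partial_z^2)^{-1}h_2 .
\]
It is divergence free when $\vec h$ is. Take $\chi=\chi_0(y/d)$, where $\chi_0$ is even, equals $1$ near $0$ and is supported in $(-\frac14,\frac14)$. Let $\vec h_d=\mathcal C_\chi\vec h_*$, extended by shear-periodicity. Let $U_d$ be its mean flow.

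By (\ref{J}), (\ref{U}) and the choice of $S$,
\begin{equation}\label{profile}
Sy+U_d=y+\bar u_*+o(1)\quad\text{in }W^{3,\infty}(-d/2,d/2).
\end{equation}
Let $p_*$ be the pressure of $\vec u_*$ minus its mean in $(x,z)$. Let $\vec f_d$ be the right side in Lemma \ref{lem-periodic} produced by $\vec h_d$ and $\chi p_*$. The function $y\chi'$ is bounded, and $\vec h_*$ and $p_*$ belong to every $H^k$. Hence $\|\vec f_d-\mathcal N(\vec h_d)\|_{\mathbf Y}=o(1)$.

Step 3: We show that $1-\mathcal N'(\vec h_d)\mathcal R$ is uniformly invertible. The operator $\mathcal N'(\vec h_d)$ is uniformly bounded from $L^2_tH^3$ to $\mathbf Y$. For fixed $d$, the operator $\mathcal R$ is compact from $\mathbf Y$ to $L^2_tH^3$, by the Aubin--Lions lemma. So it suffices to exclude a sequence with $\|\vec f_j\|_{\mathbf Y}=1$ and
\[
\vec f_j-\mathcal N'(\vec h_{d_j})\vec h_j\to0,\qquad\vec h_j=\mathcal R\vec f_j,
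\]
along which $d_j\to\infty$ and the parameters tend to $(\epsilon,\mu)$.

On bounded sets of $y$, the derivative $\partial_t\vec h_j$ is bounded in $L^2$, and the period tends to zero. So $\vec h_j$ minus its time average tends to zero there. By (\ref{U})--(\ref{profile}), any weak limit of the time averages satisfies the assumptions of Lemma \ref{lem-nondeg}, and so it is zero. By interpolation, $\vec h_j\to0$ in $L^2_tH^3_{\rm loc}$.

Consequently every term of $\mathcal N'(\vec h_{d_j})\vec h_j$ that contains a factor $\vec h_{d_j}$ tends to zero in $\mathbf Y$, because $\vec h_{d_j}$ has uniformly small tails. We are left with the equation linearized at the shear flow $Sy+U_{d_j}$, with a right side tending to zero.

Now consider the strip between two layers. By (\ref{profile}) and shear-periodicity, on $B\le y\le d_j-B$ this shear flow differs from $y+J/2$ by an error that is small in $W^{3,\infty}$ when $B$ and $j$ are large. Let $\chi$ be supported in this interval, equal to $1$ on $[2B,d_j-2B]$, with derivatives of size $O(1/B)$. Then $\mathcal C_\chi\vec h_j$, with the pressure $\chi p_j$, solves the Couette problem for the shear $y+J/2$ on the whole line.

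By Lemma \ref{lem-periodic}, all commutators with the cutoff are $O(1/B)$ in $\mathbf Y$. The whole line estimate of that lemma, after a translation in $y$, shows that $\limsup_j\|\mathcal C_\chi\vec h_j\|_{\mathbf X}\to0$ as $B\to\infty$. Together with the local convergence, this gives $\vec h_j\to0$ in $L^2_tH^3$ on the whole cell. Then $\vec f_j\to0$, a contradiction.

Step 4: Conclusion. By the contraction principle, there is a solution with $\|\vec h-\vec h_d\|_{\mathbf X}=o(1)$. It is smooth by parabolic regularity, and $\int\Sigma\,dy=\epsilon J+o(1)$.

Return to the original variables, where $\nu=\epsilon'\mu'\ell^2/S$. By (\ref{nueff}),
\[
\frac{\nu_{\rm eff}}\nu=1-\frac1{S\epsilon'd}\int_{-d/2}^{d/2}\Sigma\,dy=1+\frac{|J|+o(1)}d .
\]
By (\ref{osc}), (\ref{profile}) and Sobolev embedding, $\|\vec u\|_{L^\infty}\le C\ell$ and $\|\nabla\vec u\|_{L^\infty}\le\theta/2+o(1)$. Fix a large $d_0$ and a small neighborhood of $(\epsilon,\mu)$, and take $d\in[d_0,2d_0]$. Then $\|\nabla\vec u\|_{L^\infty}\le\theta$ and $\nu_{\rm eff}/\nu\ge1+|J|/(4d_0)$. None of these choices depends on $\nu$ or on the box.

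It remains to fit the cell into the box. For positive integers $N_1,N_2,N_3$, set
\[
\ell=\frac{L_3}{2\pi N_3},\qquad\mu'=\frac{2\pi\ell N_1}{L_1},\qquad d=\frac{L_2}{\ell N_2},\qquad\epsilon'=\frac{\nu S}{\mu'\ell^2}.
\]
The solution then satisfies (\ref{BC}) and has the periods $L_1$ and $L_3$. We may increase $d_0$ so that $S$ is as close to $1$ as needed. The conditions on $(\epsilon',\mu',d)$ then hold when, successively, $N_3$, $N_1$ and $N_2$ lie in intervals of length at least $c'L_3\nu^{-1/2}$, $c'L_1\nu^{-1/2}$ and $c'L_2\nu^{-1/2}$. In this range $\ell\le C\sqrt\nu$. For small $\nu$ this gives at least $cL_1L_2L_3\nu^{-3/2}$ choices.

Each solution has nonzero modes with $n=1$ and with $m=1$, and it has one layer in each cell. So it determines $(N_1,N_2,N_3)$, and different choices are not translates of each other. The mean of $\vec u$ vanishes by (\ref{sym}). This finishes the proof of Theorem \ref{thm-eddy}.
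\end{proof}

\begin{remark}
The time period in the original variables is $2\pi/(\mu'd)$. It is the time in which two neighboring layers slide past each other by one wavelength, and it stays bounded above and below as $\nu\to0$. The same cell solution works for all small $\nu$ up to scaling, which is why $c$ does not depend on $\nu$.
\end{remark}

\end{document}
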